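\documentclass[leqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ii}{\sqrt{-1}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Real}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Stability conditions on K\"ahler threefolds]{Bridgeland stability conditions on compact K\"ahler threefolds via Hermitian Yang-Mills metrics}
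\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every compact K\"ahler threefold, projective or not, carries Bridgeland stability conditions. Their central charges are polynomial central charges at large volume, of the kind that defines the Z-critical equation, and one stability vector works for all threefolds.

The main step is to prove the Bayer-Macr\`i-Toda inequality at large volume, up to a universal constant, for every K\"ahler class. Ample line bundles and hyperplane sections are replaced by Hermitian Yang-Mills metrics and a heat kernel estimate that is uniform in the rank.
\end{abstract}

\maketitle

\section{Introduction}

\noindent The Z-critical equations of Dervan-McCarthy-Sektnan \cite{DMS}, which include the deformed Hermitian Yang-Mills (dHYM) equation, were designed as a differential geometric counterpart of Bridgeland stability \cite{Bridgeland}. They make sense on any compact K\"ahler manifold. On every compact K\"ahler surface, Khalid and Sj\"ostr\"om Dyrefelt \cite{KSD} showed that their solvability on line bundles is locally decided by finitely many curves, under a natural positivity hypothesis. This gives a wall-chamber decomposition modelled on that of \cite{BridgelandK3}. They point to dimension three as the next case, and the PDE side has since been developed in \cite{KSD2,SSD,JLiu}.

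The categorical side of this picture has so far been largely confined to algebraic geometry. Li \cite{Li} recently proved that every projective manifold has a stability condition, by restricting from projective space. For non-projective manifolds, constructions are known in special cases such as generic K3 surfaces \cite{HMS} and generic tori \cite{Meinhardt}. This leaves the following basic question.

\begin{question}\label{Question}
On an arbitrary compact K\"ahler manifold, are there Bridgeland stability conditions whose central charges are among those defining Z-critical equations?
\end{question}

\noindent We answer it in dimension three. Let $D^b(X)$ be the bounded derived category of $\cO_X$-modules with coherent cohomology. For a K\"ahler class $\omega$ on a threefold and $a,k>0$, put
\begin{equation}\label{Eq Z}
Z_{a,k}=-\ch_3+ak^2\,\omega^2\cdot\ch_1+\ii\Big(k\,\omega\cdot\ch_2-\frac{k^3}{2}\,\omega^3\ch_0\Big).
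\end{equation}
In the terminology of \cite{Bayer,DMS}, this is the polynomial central charge with K\"ahler class $k\omega$, stability vector $(-1,\ii,a,-\ii/2)$ and trivial unipotent class. We call $\omega$ \emph{admissible} if it takes rational values on $H^4(X,\QQ)\cap H^{2,2}(X)$. Since $H^{1,1}$ and $H^{2,2}$ are dual, admissible classes are dense in the K\"ahler cone of every compact K\"ahler threefold.

\begin{theorem}\label{Thm main}
There is a universal constant $a_0$ with the following property. Let $X$ be a compact K\"ahler threefold and $\omega$ an admissible K\"ahler class. Then there is $k_0$ such that, for all $a>a_0$ and all $k\geq k_0$ with $k^2\omega^3\in\QQ$, the function $Z_{a,k}$ is the central charge of a Bridgeland stability condition on $D^b(X)$. It has the support property with respect to
$$v=(\ch_0,\ \ch_1,\ \omega\cdot\ch_2,\ \ch_3),$$
and all skyscraper sheaves are stable of phase one. In particular, every compact K\"ahler threefold carries a Bridgeland stability condition.
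\end{theorem}

\noindent The support property is the inequality $\|v(E)\|\leq \mathrm{const}\cdot|Z_{a,k}(E)|$ for semistable $E$. It is the hypothesis needed for Bridgeland's deformation theorem and for the proof of \cite[Proposition 9.3]{BridgelandK3}. We thus obtain, on any K\"ahler threefold, the kind of decomposition that served as the model in \cite{KSD}.

\begin{corollary}
The stability conditions on $D^b(X)$ with the support property with respect to $v$ form a non-empty complex manifold. It has a locally finite wall-chamber decomposition for the semistability of any finite set of objects.
\end{corollary}

\subsection{Main result for the third Chern character}

Bayer-Macr\`i-Toda \cite{BMT} proposed to construct stability conditions on projective threefolds by tilting twice. The first tilt is an abelian category of two-term complexes, with the slope function
$$\nu=\frac{\omega\cdot\ch_2-\frac{k^2}{2}\,\omega^3\ch_0}{\omega^2\cdot\ch_1}$$
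(see Section \ref{Subsection tilt}). The second tilt requires an upper bound on $\ch_3$ for $\nu$-semistable complexes. We prove such a bound with no rationality hypothesis.

\begin{theorem}\label{Thm BMT}
Let $X$ be a compact K\"ahler threefold and $\omega$ any K\"ahler class. There is $k_0$ such that, for $k\geq k_0$, every $\nu$-semistable complex $E$ with $|\nu(E)|\leq k/4$ satisfies
$$\ch_3(E)\leq a_0\,k^2\,\omega^2\cdot\ch_1(E).$$
Here $a_0$ is the universal constant of Theorem \ref{Thm main}.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item For a projective threefold with a polarization, inequalities of this type are known by work of Cheng-Feyzbakhsh \cite{CF}, Rekuski \cite{Rekuski}, Li-Liu-Perry-Zhao \cite{LLPZ} and OpenAI \cite{OpenAI}, in part with sharper constants. Stronger existence results are also known there, see \cite{LLL,OpenAI}. In that setting we contribute only a new method. Theorem \ref{Thm main} is new for non-projective threefolds. Theorem \ref{Thm BMT} is new for these and for transcendental classes on projective ones.
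\item Our constant is not sharp. The value conjectured in \cite{BMT} for $\nu=0$ is $1/6$, and the dHYM central charge corresponds to $a=3/2$ after rescaling the imaginary part. We do not prove that $a_0<3/2$, so the dHYM charge itself is not covered.
\item Our support property controls $\omega\cdot\ch_2$ but not the whole class $\ch_2$. This is why Theorem \ref{Thm main} concerns a dense set of K\"ahler classes.
\end{enumerate}
\end{remark}

\subsection{Strategy of proof}

By Riemann-Roch it is enough to bound $\Hom(L,E)$ and $\Hom(E,L[1])$, for a few fixed line bundles $L$, linearly in the degree of $E$. To do so we pass to the cone of the evaluation map $L\otimes\Hom(L,E)\to E$. Both ideas come from the projective theory, see \cite{BMS,LiQuintic,FKLR}. The bound itself is a version for tilt stability of the mass-Hom bounds of \cite{HLR}.

In the projective case one can continue by restricting to surfaces and curves, but a K\"ahler threefold may contain neither. We argue instead as follows. If $E$ had too many sections, the cone would produce stable sheaves of very small slope, with almost as many sections as their rank. Semistability of $E$ bounds their second Chern character in terms of their degree. For a Hermitian Yang-Mills metric, the sections form an almost unitary frame, and this forces their covariant derivatives to concentrate, at each point, in a subspace of small dimension. These derivatives are also orthogonal in $L^2$. As in the Lieb-Thirring inequality \cite{LT,Rumin}, they must then have large energy. But their energy is bounded by the Yang-Mills energy, and hence by the second Chern character.

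\subsection{Outline of the paper}

Section \ref{Section prelim} fixes notation and recalls tilt stability. Section \ref{Section heat} contains the analytic estimate. Theorem \ref{Thm BMT} is proved in Section \ref{Section BMT}, and Theorem \ref{Thm main} in Section \ref{Section stab}.

\section{Preliminaries}\label{Section prelim}

\subsection{Coherent sheaves and notation}

Throughout, $X$ is a connected compact K\"ahler threefold, $\cO=\cO_X$ and $\hom=\dim\Hom$. We use the following standard facts. The category $\Coh(X)$ is Noetherian. The Chern character takes values in a finitely generated group of rational Hodge classes, and for a sheaf supported in codimension $p$ its first term is the class $\ch_p$ of the support cycle \cite{AH,Grivaux}. Riemann-Roch \cite{OTT} and Serre duality \cite{RR} hold in $D^b(X)$. A reflexive sheaf is locally free outside a finite set.

It is convenient to measure $\ch_1$ and $\ch_2$ with slightly different classes. Fix K\"ahler forms $\theta,\omega$, whose classes we denote by the same letters, such that
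\begin{equation}\label{Eq close}
\int_X\theta^3=\int_X\omega^3=:V,\qquad |\omega-\theta|_\theta\leq\delta_0 .
\end{equation}
Here $\delta_0>0$ is a small universal constant, restricted in Lemma \ref{Lem Bogomolov} and Theorem \ref{Thm BMT general}. For Theorem \ref{Thm BMT} one takes $\theta=\omega$. Pointwise norms refer to $\theta$, linear maps carry the Hilbert-Schmidt norm unless otherwise stated, and functions are integrated against $\theta^3$. The letter $C$ denotes universal constants, while $C_X$ may depend on $(X,\theta,\omega)$. Neither depends on any sheaf or on its rank.

Write
$$r=\ch_0,\qquad R=Vr,\qquad d=\theta^2\cdot\ch_1,\qquad e=\omega\cdot\ch_2,\qquad \mu=d/R .$$
Stability of sheaves means $\mu$-stability. The \emph{slopes} of a sheaf are those of its Harder-Narasimhan (HN) factors, with torsion having slope $+\infty$. For a torsion-free sheaf, the HN filtration can be refined to one with stable torsion-free quotients \cite[Chapter V]{Kobayashi}, which we call its \emph{stable factors}.

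For $\xi\in H^{1,1}(X,\RR)$, let $\|\xi\|$ be the supremum of $\xi\cdot[\eta]$ over closed real $(2,2)$-forms with $|\eta|\leq1$. A torsion sheaf $T$ satisfies $\|\ch_1(T)\|\leq Cd(T)$. A torsion-free sheaf $P$ satisfies
\begin{equation}\label{Eq dual}
e(P^\vee)=e(P^{\vee\vee})\geq e(P),
\end{equation}
with equality exactly when $P^{\vee\vee}/P$ has finite support.

\subsection{Hermitian Yang-Mills metrics}

\begin{theorem}[Bando-Siu {\cite[Theorems 2 and 3]{BandoSiu}}]\label{Thm BS}
Let $P$ be a stable reflexive sheaf with singular set $\Sigma$. Then $P|_{X\setminus\Sigma}$ has a smooth Hermitian metric whose curvature $\Theta=\frac{\ii}{2\pi}F_P$ is square integrable and satisfies $\Lambda_\theta\Theta=3\mu(P)\,\mathrm{Id}$. Local holomorphic sections of $P$ have locally bounded norm, also near $\Sigma$.
\end{theorem}

\noindent For a stable torsion-free sheaf $P$ we set
$$c(P):=R(P)\mu(P)^2-e(P).$$
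The next lemma is a weakened Bogomolov inequality, which tolerates the difference between $\omega$ and $\theta$.

\begin{lemma}\label{Lem Bogomolov}
If $\delta_0$ is small enough, then every stable torsion-free sheaf $P$ satisfies
$$\int|\Theta|^2\leq C\,c(P),\qquad \|\ch_1(P)\|^2\leq C\,R(P)\,c(P),$$
where $\Theta$ is the curvature of $P^{\vee\vee}$. If $c(P)=0$, then outside a finite set $P$ agrees with a unitary flat bundle on $X$.
\end{lemma}

\begin{proof}
By \eqref{Eq dual} we may assume that $P$ is reflexive. The Chern-Weil formulas for $\ch_1$ and $\ch_2$ remain valid. Indeed, near a point of $\Sigma$ a closed test form has a primitive of size $O(|z|)$. Cutting off this primitive at scale $\rho$ gives cohomologous test forms that vanish near $\Sigma$ and stay bounded as $\rho\to0$. We can pass to the limit since $\Theta\in L^2$.

Write $\Theta=\mu\theta\,\mathrm{Id}+\Theta_0$ with $\Theta_0$ primitive. Then
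$$R\mu^2-\frac12\int_X\tr\Theta^2\wedge\theta=\frac12R\mu^2-\frac12\int_X\tr\Theta_0^2\wedge\theta\geq C^{-1}\int|\Theta|^2 .$$
Replacing $\theta$ by $\omega$ on the left changes it by at most $C\delta_0\int|\Theta|^2$. This gives the first inequality, and the second follows from $|\tr\Theta|^2\leq r|\Theta|^2$. If $c(P)=0$, then $P$ is flat on $X\setminus\Sigma$, which has the same fundamental group as $X$.
\end{proof}

\subsection{Tilt stability}\label{Subsection tilt}

For $\beta\in\RR$, let $\Coh^\beta\subseteq D^b(X)$ consist of the complexes $A$ with cohomology sheaves in degrees $-1$ and $0$, such that $\cH^{-1}(A)$ has slopes $\leq\beta$ and $\cH^0(A)$ has slopes $>\beta$. This is the heart of a bounded t-structure, and $d\geq0$ on $\Coh^0$.

Each $A\in\Coh^\beta$ has a filtration in $\Coh^\beta$ whose successive quotients $A_1,A_2,\dots$ are, in this order:
\begin{itemize}
\item the shifts $P[1]$ of the stable factors of $\cH^{-1}(A)$, by non-increasing slope;
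\item the torsion subsheaf of $\cH^0(A)$;
\item the stable factors $P$ of $\cH^0(A)$ modulo torsion, by non-increasing slope.
\end{itemize}
We call the $A_j$ the \emph{pieces} of $A$. We write $\mu_j,R_j,c_j$ for the invariants of the underlying sheaf $P$, and set $1/\mu_j=0$ for the torsion piece. If $A\in\Coh^0$, the other pieces satisfy
\begin{equation}\label{Eq pieces}
d(A_j)=R_j|\mu_j|,\qquad e(A_j)=\pm(R_j\mu_j^2-c_j),
\end{equation}
with the minus sign for the shifted ones.

Given $k>0$, put $f=e-k^2R/2$. On $\Coh^0$ put $\nu=f/d$, with $\nu=+\infty$ when $d=0$. By \eqref{Eq pieces} and Lemma \ref{Lem Bogomolov}, an object with $d=0$ has $f\geq0$, with equality exactly for sheaves of finite support. A non-zero $E\in\Coh^0$ is \emph{$\nu$-semistable} if $\nu(A)\leq\nu(E/A)$ for all subobjects $0\neq A\neq E$. If moreover $\nu(E)$ is finite, then $f-\nu(E)d$ is non-positive on subobjects and non-negative on quotients of $E$. In that case $\Hom(T,E)=0$ for all sheaves $T$ of dimension at most one.

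We will often use summation by parts in the following form.

\begin{lemma}\label{Lem Abel}
Suppose that $x_1+\dots+x_l\leq0$ for all $l\leq m$, and that $w_1\geq\dots\geq w_m$. If $w_m\geq0$ or $\sum x_j=0$, then $\sum w_jx_j\leq0$. \qed
\end{lemma}

\noindent The next estimate is the support property of tilt stability (compare \cite{BMS}). We give a direct proof, valid for real classes.

\begin{lemma}\label{Lem tilt support}
Every $\nu$-semistable $E$ satisfies $k|R(E)|+\|\ch_1(E)\|\leq C\big(d(E)+|f(E)|/k\big)$.
\end{lemma}

\begin{proof}
Let $E_j$ be the pieces of $E$, and put $m_j=\max(|\mu_j|,k)$. Let $w_j$ be $1/m_j$ on the shifted pieces, $0$ on the torsion piece, and $-1/m_j$ on the others. This sequence is non-increasing, and
$$\sum w_jf(E_j)\leq|f(E)|/k .$$
For finite $\nu(E)$ this follows from Lemma \ref{Lem Abel} with $x_j=f(E_j)-\nu(E)d(E_j)$. For $\nu(E)=+\infty$ it holds because all $f(E_j)\geq0$. Using \eqref{Eq pieces} and $R_j\mu_j^2/m_j\leq d(E_j)$, we obtain
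$$\sum\frac{c_j+k^2R_j/2}{m_j}\leq d(E)+|f(E)|/k,$$
where the torsion piece is omitted. The lemma follows, since $kR_j\leq R_jm_j\leq k^2R_j/m_j+d(E_j)$ and, by Lemma \ref{Lem Bogomolov}, $\|\ch_1(E_j)\|\leq C(c_j/m_j+R_jm_j)$.
\end{proof}

\section{Stable sheaves with many sections}\label{Section heat}

\subsection{A heat kernel estimate}

Let $\square=-\ii\Lambda_\theta\partial\bar\partial$ act on functions, and let $p_t$ be the kernel of $e^{-t\square}$. By the short time asymptotics and the spectral gap, there are a universal constant $C_0$ and a time $t_*>0$, depending on $(X,\theta)$, such that
\begin{equation}\label{Eq heat}
p_t\leq C_0t^{-3}\quad(0<t\leq t_*),\qquad \int_{t_*}^\infty\sup|p_t-V^{-1}|\,dt\leq C_X .
\end{equation}

\begin{proposition}\label{Prop heat}
There are universal constants $C_1,C_2,\tau_1>0$, and a time $t_X>0$, with the following property. Let $0<t\leq t_X$, and let $P$ be a stable reflexive sheaf of rank $r$ and degree $d$, with $0<d/r\leq\tau_1t^2$. Then
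\begin{equation}\label{Eq heat estimate}
r\leq C_1t\,\frac{r}{d}\,c(P)+(1+C_2Vt^{-3})\big(r-h^0(P)\big).
\end{equation}
\end{proposition}

\noindent The last term is allowed to be negative. This will let us sum \eqref{Eq heat estimate} over the factors of a filtration.

\begin{proof}
Put $h=h^0(P)$, which we may assume positive, and $\varepsilon=6\pi d/r$. By decreasing $t_X$ we can make $\varepsilon$ as small as we like in terms of $X$. Give $P$ the metric of Theorem \ref{Thm BS}, so that $\ii\Lambda_\theta F_P=\varepsilon/V$. Give $H^0(P)$ the norm $|s|^2=V^{-1}\int|s(x)|^2$. For $x\notin\Sigma$ consider the linear maps
$$S(x):H^0(P)\to P_x,\quad s\mapsto s(x),\qquad U(x):H^0(P)\to(\Omega^1\otimes P)_x,\quad s\mapsto\nabla s(x).$$
Put $\Gamma=S^*S$ and $D=1-\Gamma$. Then $D\leq 1$ and $\int D=0$. The Bochner formula reads
\begin{equation}\label{Eq Bochner}
\square D=U^*U-\frac{\varepsilon}{V}\Gamma .
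\end{equation}

The singular points cause no difficulty. Since $S$ is bounded, the Caccioppoli inequality shows that $\int_{B_\rho}|U|^2=O(\rho^4)$ on balls around points of $\Sigma$. Let $\chi_\rho$ be a cutoff at scale $\rho$ that vanishes near $\Sigma$. Then $\int|\square\chi_\rho|$ and $\int|\nabla\chi_\rho|^2(1+|U|^2)$ tend to zero. Hence \eqref{Eq Bochner} holds on $X$ in the sense of distributions, and the integrations by parts below are justified. Integrating \eqref{Eq Bochner} gives
\begin{equation}\label{Eq orthogonal}
\int U^*U=\varepsilon\,\mathrm{Id},\qquad \int|U|^2=\varepsilon h .
\end{equation}

\smallskip
\noindent\emph{Step 1: $S$ is almost unitary, up to an error of small rank.} Put $\gamma=1/12$. We have $\square\Gamma\leq\varepsilon\Gamma/V$. Green's formula, with a non-negative Green function, therefore gives $\sup\|\Gamma\|_{\mathrm{op}}\leq1+C_X\varepsilon\sup\|\Gamma\|_{\mathrm{op}}$. So for small $\varepsilon$,
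\begin{equation}\label{Eq upper}
0\leq\Gamma\leq1+\gamma .
\end{equation}

For the opposite bound, write $D=\int_0^\infty e^{-u\square}(\square D)\,du$. Split the integral at $t_0=(C_0\varepsilon/\gamma)^{1/2}\leq t_*$ and at $t_*$. By \eqref{Eq heat}, \eqref{Eq Bochner} and \eqref{Eq orthogonal},
$$D\leq D_1+\tfrac12C_0\varepsilon t_0^{-2}+C_X\varepsilon\leq D_1+\gamma,\qquad D_1:=\int_0^{t_0}e^{-u\square}(U^*U)\,du .$$
Here $D_1\geq0$ and $\int\tr D_1=t_0\varepsilon h$.

Let $\Pi(x)$ and $\Pi'(x)$ be the spectral projections of $1-S^*S$ and $1-SS^*$ for the eigenvalues greater than $2\gamma$. On the range of $\Pi$, the quadratic form $D_1$ is at least $\gamma$, so $\gamma\rk\Pi\leq\tr D_1$. Moreover, $S^*S$ and $SS^*$ have the same non-zero eigenvalues. Therefore
\begin{equation}\label{Eq ranks}
\int\rk\Pi\leq C\varepsilon^{3/2}h,\qquad \rk\Pi'=r-h+\rk\Pi .
\end{equation}

\smallskip
\noindent\emph{Step 2: $U$ concentrates on the error.} The sections are holomorphic, so $S^*U=\partial\Gamma$. By \eqref{Eq upper} we have $-D\Gamma\leq2\gamma$. Hence
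$$\int|S^*U|^2=\int\tr(D\,\square D)\leq\int\tr(DU^*U)+2\gamma\varepsilon h .$$
Now $|U|^2=\langle(1-SS^*)U,U\rangle+|S^*U|^2$, while $D\leq2\gamma+\Pi$ and $1-SS^*\leq2\gamma+\Pi'$. Since $6\gamma=1/2$, it follows from \eqref{Eq orthogonal} that
\begin{equation}\label{Eq concentration}
\frac{\varepsilon h}{2}\leq\int|\Pi'U|^2+\int|U\Pi|^2 .
\end{equation}

\smallskip
\noindent\emph{Step 3: concentration costs energy.} Let $\mathcal L$ be the Friedrichs extension of $\frac12\nabla^*\nabla$ on sections of $\Omega^1\otimes P$ over $X\setminus\Sigma$. For compactly supported sections $\sigma$, the Bochner-Kodaira formula gives
$$\int|\nabla^{1,0}\sigma|^2=\int|\bar\partial\sigma|^2+\int\langle\ii\Lambda_\theta F_{\Omega^1\otimes P}\,\sigma,\sigma\rangle\leq\int|\bar\partial\sigma|^2+C_X\int|\sigma|^2 .$$
Apply this to $\chi_\rho\nabla s$, using $|\bar\partial\nabla s|=|F_Ps|$, and let $\rho\to0$. We find that $U$ lies in the form domain of $\mathcal L$. By \eqref{Eq upper} and Lemma \ref{Lem Bogomolov},
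$$\int|\nabla U|^2\leq C\,c(P)+C_X\varepsilon h .$$

Put $U_t=e^{-t\mathcal L}U$. The spectral theorem gives $\int|U-U_t|^2\leq t\int|\nabla U|^2$. By Kato's inequality, $|e^{-t\mathcal L}\sigma|\leq e^{-t\square}|\sigma|$ for every $\sigma$ (see \cite{HSU,Guneysu}). So for $t\leq t_*$ and $s\in H^0(P)$,
$$|U_t(x)s|^2\leq e^{-t\square}\big(|\nabla s|^2\big)(x)\leq C_0t^{-3}\varepsilon|s|^2 .$$
This bounds the \emph{operator} norm of $U_t(x)$. Since $\Omega^1$ has rank three, we deduce that
$$|\Pi'U_t|^2+|U_t\Pi|^2\leq C_0t^{-3}\varepsilon\,(3\rk\Pi'+\rk\Pi).$$
Now insert $U=(U-U_t)+U_t$ in \eqref{Eq concentration}, and use \eqref{Eq ranks}. The result is
$$\frac{\varepsilon h}{2}\leq Ct\,c(P)+\big(C_Xt+C\varepsilon^{3/2}t^{-3}\big)\varepsilon h+6C_0\,\varepsilon Vt^{-3}(r-h).$$
For small $t_X$ and small universal $\tau_1$, the bracket in the middle is at most $1/4$. Absorbing that term, dividing by $\varepsilon/4$ and adding $r-h$ to both sides gives \eqref{Eq heat estimate}.
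\end{proof}

\subsection{A key proposition}

Slope zero is excluded from Proposition \ref{Prop heat}, so we treat it separately. Let $g$ be the cardinality of a finite generating set of $\pi_1(X)$.

\begin{lemma}\label{Lem flat}
Let $W$ be a semistable reflexive sheaf of slope zero, with $e(W)\geq0$ and $H^0(W)=0$. Then $r(W)\leq(g+1)\big(r(W)-\hom(W,\cO)\big)$.
\end{lemma}

\begin{proof}
Put $h=\hom(W,\cO)$, and let $N$ and $I$ be the kernel and image of the natural map $W\to\cO^h$. By semistability, $d(I)=0$. The Pl\"ucker coordinates of $I\subseteq\cO^h$ are then sections of a line bundle of degree zero, so they are proportional. Thus $I$ lies in a constant subbundle of rank $r(I)$. The components of the map are linearly independent, so $r(I)=h$. Hence $\cO^h/I$ has dimension at most one, and $e(I)\leq0$.

The stable factors $N_j$ of $N$ have slope zero, so $e(N)=-\sum c(N_j)\leq0$. Since $e(W)\geq0$, we get $e(I)=0$ and $c(N_j)=0$ for all $j$. Outside a finite set $\Sigma$ we therefore have an exact sequence
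$$0\to N\to W\to\cO^h\to0,$$
in which $N$ is an iterated extension of unitary flat bundles $N_j'$ defined on $X$.

As $W$ is reflexive, $H^0(X\setminus\Sigma,W)=0$. So $h\leq\sum\dim H^1(X\setminus\Sigma,N_j')$. Removing a set of codimension three does not change $H^1$ of a vector bundle \cite{Scheja}. By Hodge theory, $H^1(X,N_j')$ embeds in the first cohomology of the underlying local system, which has dimension at most $g\,r(N_j')$. Hence $h\leq g\,r(N)=g(r(W)-h)$, which is the claim.
\end{proof}

\begin{proposition}\label{Prop key}
There are a universal constant $\tau>0$, and a constant $K_0$ depending on $(X,\theta,\omega)$, such that the following holds for $K\geq K_0$. Let $W$ be a reflexive sheaf such that
\begin{enumerate}
\item $H^0(W)=0$, and all slopes of $W$ lie in $[-\tau/(VK^2),0]$;
\item $-e(W')\leq K|d(W')|$ for every term $W'\subseteq W$ of the HN filtration.
\end{enumerate}
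Then $r(W)\leq CVK^3\big(r(W)-\hom(W,\cO)\big)$.
\end{proposition}

\begin{proof}
Put $t=1/(4C_1K)$, $\tau=\tau_1/(4C_1)^2$ and $\kappa=1+C_2Vt^{-3}$. Choose $K_0$ so that, for $K\geq K_0$,
$$t\leq t_X,\qquad \tau/(VK^2)\leq K,\qquad g+1\leq\kappa\leq CVK^3 .$$
Let $W^0\subseteq W$ be the HN term of slope zero, or $0$ if there is none. By (2) we have $e(W^0)\geq0$, so Lemma \ref{Lem flat} applies to it. By Lemma \ref{Lem Bogomolov}, in fact $e(W^0)=0$.

Let $P_1,P_2,\dots$ be the stable factors of $W/W^0$. Write $r_j=r(P_j)$, $d_j=|d(P_j)|$ and $h_j=\hom(P_j,\cO)$. Since $c(P_j)\leq Kd_j-e(P_j)$, hypothesis (2) gives
$$\sum_{j\leq l}\big(c(P_j)-2Kd_j\big)\leq0$$
whenever $l$ is the last index of an HN factor. The weights $r_j/d_j$ are positive, constant on each HN factor, and non-increasing. Grouping terms by HN factors, we obtain from Lemma \ref{Lem Abel} that
$$\sum\frac{r_j}{d_j}\,c(P_j)\leq2K\sum r_j .$$
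Apply Proposition \ref{Prop heat} to each $P_j^\vee$, noting that $c(P_j^\vee)\leq c(P_j)$, and sum. This gives $\sum r_j\leq\frac12\sum r_j+\kappa\sum(r_j-h_j)$. Together with Lemma \ref{Lem flat}, it yields
$$r(W)\leq2\kappa\Big(r(W)-\hom(W^0,\cO)-\sum h_j\Big)\leq2\kappa\big(r(W)-\hom(W,\cO)\big).$$
\end{proof}

\section{Proof of the main theorem for the third Chern character}\label{Section BMT}

\noindent In this section $E$ is $\nu$-semistable with $|\nu(E)|\leq k/4$. All lower bounds imposed on $k$ are independent of $E$.

\subsection{Changing the heart and twisting}

Put $f_E=f-\nu(E)d$. The following lemma is a direct version of the familiar fact that semistability persists along a numerical wall.

\begin{lemma}\label{Lem heart}
The slopes of $\cH^{-1}(E)$ are less than $-k/2$, and those of $\cH^0(E)$ are greater than $k/2$. For $0\leq\beta\leq k/2$, we have $f_E\leq0$ on subobjects of $E$ in $\Coh^\beta$, and $f_E\geq0$ on quotients of $E$ in $\Coh^{-\beta}$.
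\end{lemma}

\begin{proof}
A stable sheaf $P$ with $|\mu(P)|\leq k/2$ satisfies
\begin{equation}\label{Eq negative}
f_E(P)\leq R(P)k^2\big(\tfrac14+\tfrac18-\tfrac12\big)<0 .
\end{equation}
So the first piece of $E$ cannot be $P[1]$, and the last cannot be $P$. This proves the first claim.

Let $A\subseteq E$ in $\Coh^\beta$. Then $A\in\Coh^0$, because $\cH^{-1}(A)\subseteq\cH^{-1}(E)$. The kernel of $A\to E$ in $\Coh^0$ is the part $N$ of $\cH^{-1}(E/A)$ with slopes in $(0,\beta]$. By \eqref{Eq negative} and semistability, $f_E(A)=f_E(N)+f_E(A/N)\leq0$.

Let $B=E/A$ in $\Coh^{-\beta}$. Then $B\in\Coh^0$, because $\cH^0(B)$ is a quotient of $\cH^0(E)$. The cokernel of $E\to B$ in $\Coh^0$ is $N[1]$, where $N$ is the part of $\cH^0(A)$ with slopes in $(-\beta,0]$. Thus $f_E(B)\geq-f_E(N)\geq0$.
\end{proof}

\noindent Twisting by a line bundle need not preserve semistability, but it preserves what we need.

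\begin{lemma}\label{Lem twist}
Fix a line bundle $L$, and put $E'=E\otimes L^{-1}$, $b=k/4$ and $K=22k$. If $k$ is large enough, then:
\begin{enumerate}
\item $\cH^{-1}(E')$ has slopes $<-b$, $\cH^0(E')$ has slopes $>b$, and $d(E')\leq2d(E)$;
\item $e\leq Kd$ on subobjects of $E'$ in $\Coh^b$;
\item $-e\leq Kd$ on quotients of $E'$ in $\Coh^{-b}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that $k\geq8$ and $|\mu(L)|\leq k/16$. Then (1) follows from Lemma \ref{Lem heart}.

Let $A'$ be a subobject as in (2), or a quotient as in (3), and put $A=A'\otimes L$. This is a subobject of $E$ in $\Coh^{b+\mu(L)}$, or a quotient of $E$ in $\Coh^{-b+\mu(L)}$. In both cases $A\in\Coh^0$, and all its pieces have $|\mu_j|\geq k/8$. So $kR_j\leq8d(A_j)$, which implies
\begin{equation}\label{Eq compare}
d(A)\leq2d(A'),\qquad |e(A_j)-f_E(A_j)|\leq5k\,d(A_j).
\end{equation}
For a non-torsion piece, Lemma \ref{Lem Bogomolov} gives $\|\ch_1(A_j)\|\leq C(c_j/|\mu_j|+d(A_j))$. By \eqref{Eq pieces} we have $c_j/|\mu_j|=d(A_j)-e(A_j)/\mu_j$. Hence there is $\lambda>0$, depending only on $(X,\theta,\omega,L)$, such that
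\begin{equation}\label{Eq twist}
|e(A_j\otimes L^{-1})-e(A_j)|\leq\lambda\big(2d(A_j)-e(A_j)/\mu_j\big)
\end{equation}
for all pieces, including the torsion one. Assume also that $k\geq8\lambda$.

In case (2), put $w_j=1-\lambda/\mu_j$. These weights lie in $[0,2]$ and are non-increasing. By Lemma \ref{Lem heart} and \eqref{Eq compare}, the partial sums of $e(A_j)-5k\,d(A_j)$ are non-positive. Then \eqref{Eq twist} and Lemma \ref{Lem Abel} give
$$e(A')\leq\sum w_je(A_j)+2\lambda d(A)\leq(10k+2\lambda)d(A)\leq Kd(A').$$

In case (3), list the pieces in reverse order, so that partial sums correspond to quotients of $A$. In this order the weights $w_j=1+\lambda/\mu_j\in[0,2]$ are non-increasing, and the partial sums of $-e(A_j)-5k\,d(A_j)$ are non-positive. As before,
$$-e(A')\leq-\sum w_je(A_j)+2\lambda d(A)\leq Kd(A').$$
\end{proof}

\noindent The same inequalities hold for trivial bundles.

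\begin{lemma}\label{Lem trivial}
We have $e\leq Kd$ on subobjects of $\cO^n[1]$ in $\Coh^b$, and $-e\leq Kd$ on quotients of $\cO^n$ in $\Coh^{-b}$.
\end{lemma}

\begin{proof}
Let $A\subseteq\cO^n[1]$ in $\Coh^b$. The quotient is $Q[1]$ for a sheaf $Q$, and $\cO^n\to Q\to\cH^0(A)\to0$ is exact. So the slopes of $Q$ lie in $[0,b]$. Since $c\geq0$ on its stable factors, $e(A)=e(Q)\leq b\,d(Q)\leq Kd(A)$.

Let $\cO^n\to B$ be a quotient in $\Coh^{-b}$. The kernel is a sheaf $N$, and $0\to\cH^{-1}(B)\to N\to\cO^n$ is exact. So the slopes of $N$ lie in $(-b,0]$, and $-e(B)=e(N)\leq b|d(N)|\leq Kd(B)$.
\end{proof}

\subsection{A linear bound on sections}

\begin{proposition}\label{Prop Hom}
Fix a line bundle $L$. If $k$ is large enough, then
$$\hom(L,E)+\hom(E,L[1])\leq Ck^2d(E).$$
\end{proposition}

\begin{proof}
Keep the notation of Lemma \ref{Lem twist}, and assume that $K\geq K_0$ and $Vk^3\geq1$. Put $F=\cH^{-1}(E')$, $G=\cH^0(E')$, $d'=d(E')$ and $\delta=\tau/(VK^2)$. By Lemma \ref{Lem twist}(1),
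\begin{equation}\label{Eq FG}
R(F)+R(G)\leq4d'/k,\qquad r(F)+r(G)\leq4k^2d' .
\end{equation}

\smallskip
\noindent\emph{Step 1: the bound on $n=\hom(\cO,E')$.} Let $M$ be the cone of the evaluation map $\cO^n\to E'$, and put $W_0=\cH^{-1}(M)$. We have exact sequences
$$0\to E'\to M\to\cO^n[1]\to0,\qquad 0\to F\to W_0\to\cO^n\to G,$$
in $\Coh^b$ and in $\Coh(X)$ respectively. The second shows that $W_0$ has slopes $\leq0$, that $|d(W_0)|\leq d'$, and that $n\leq r(W_0)+r(G)$.

We have $H^0(F)=0$, and evaluation induces an isomorphism on $\Hom(\cO,-)$. Hence $H^0(W_0)=\Hom(\cO,M[-1])=0$. The sheaf $T=W_0^{\vee\vee}/W_0$ has dimension at most one, and is a subobject of $W_0[1]\subseteq M$. It has no non-zero maps to $E'$ or to $\cO[1]$, so $T=0$ and $W_0$ is reflexive.

For every HN term $W'\subseteq W_0$, the shift $W'[1]$ is a subobject of $M$ in $\Coh^b$. It is therefore an extension of a subobject of $\cO^n[1]$ by a subobject of $E'$. Lemmas \ref{Lem twist} and \ref{Lem trivial} give $-e(W')\leq K|d(W')|$.

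Let $W\subseteq W_0$ be the HN term made up of the factors of slope $\geq-\delta$. We have just checked that it satisfies the hypotheses of Proposition \ref{Prop key}. The map $W\to\cO^n$ has generic rank at least $r(W)-r(F)$, so $\hom(W,\cO)\geq r(W)-r(F)$. By \eqref{Eq FG},
$$r(W)\leq CK^3R(F)\leq Ck^2d' .$$
The slopes of $W_0/W$ are less than $-\delta$, so $r(W_0/W)\leq K^2d'/\tau$. Altogether, $n\leq Ck^2d'$.

\smallskip
\noindent\emph{Step 2: the bound on $n=\hom(E',\cO[1])$.} Form the universal extension $M$ in $\Coh^{-b}$, and put $Q_0=\cH^0(M)$. We have exact sequences
$$0\to\cO^n\to M\to E'\to0,\qquad F\to\cO^n\to Q_0\to G\to0 .$$
So $Q_0$ has slopes $\geq0$, and we have $d(Q_0)\leq d'$ and $n\leq r(Q_0)+r(F)$. Since $\Hom(E',\cO)=\Hom(G,\cO)=0$, universality gives $\Hom(Q_0,\cO)=\Hom(M,\cO)=0$.

Let $Q$ be the quotient of $Q_0$ made up of the HN factors of slope $\leq\delta$, and put $W=Q^\vee$. Then $W$ is reflexive, has no sections, and has slopes in $[-\delta,0]$. Its HN terms are the duals of the HN quotients $Q'$ of $Q$. Each $Q'$ is a quotient of $M$ in $\Coh^{-b}$, and hence an extension of a quotient of $E'$ by a quotient of $\cO^n$. By \eqref{Eq dual} and Lemmas \ref{Lem twist} and \ref{Lem trivial},
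$$-e(Q'^\vee)\leq-e(Q')\leq Kd(Q').$$
Thus Proposition \ref{Prop key} applies to $W$. The cokernel of $\cO^n\to Q$ is a quotient of $G$, so $\hom(W,\cO)\geq h^0(Q)\geq r(W)-r(G)$. It follows that $r(Q)\leq CK^3R(G)\leq Ck^2d'$. The kernel of $Q_0\to Q$ has rank at most $K^2d'/\tau$. Again $n\leq Ck^2d'$, and $d'\leq2d(E)$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm BMT}}

We prove it for any pair of forms as in \eqref{Eq close}.

\begin{theorem}\label{Thm BMT general}
There are universal constants $\delta_0,a_0>0$ such that, for $k\geq k_0(X,\theta,\omega)$, every $\nu$-semistable $E$ with $|\nu(E)|\leq k/4$ satisfies
$$\omega^2\cdot\ch_1(E)\geq\tfrac12d(E),\qquad \ch_3(E)\leq a_0k^2\,\omega^2\cdot\ch_1(E).$$
\end{theorem}

\begin{proof}
Lemma \ref{Lem tilt support} gives $\|\ch_1(E)\|\leq Cd(E)$. Hence $|\omega^2\cdot\ch_1(E)-d(E)|\leq C\delta_0d(E)$, which proves the first inequality for small $\delta_0$.

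The hypercohomology of $E$ and of its twists lies in degrees $-1,\dots,3$, so $\chi\leq h^0+h^2$. Let $\Omega^3$ be the canonical bundle. By Riemann-Roch and Serre duality,
\begin{align*}
2\ch_3(E)+2\,\mathrm{td}_2(X)\cdot\ch_1(E)&=\chi(E)+\chi(E\otimes\Omega^3)\\
&\leq\hom(\cO,E)+\hom(E,\Omega^3[1])\\
&\qquad+\hom((\Omega^3)^{-1},E)+\hom(E,\cO[1]).
\end{align*}
Proposition \ref{Prop Hom} now gives $\ch_3(E)\leq(Ck^2+C_X)d(E)$. For $k^2\geq C_X$, this and the first inequality imply the second.
\end{proof}

\section{Proof of the main theorem for stability conditions}\label{Section stab}

\noindent We now carry out the double tilt of \cite{BMT}. We include the finiteness arguments, which follow the projective ones, to make clear that they need no ample line bundle.

\subsection{Tilting Noetherian hearts}

Let $\cA$ be a Noetherian heart of a bounded t-structure. Let $\phi,\psi:K_0(\cA)\to\RR$ be additive functions with discrete images. Assume that $\phi\geq0$ on $\cA$, and that $\psi\geq0$ on objects with $\phi=0$. Define semistability for the slope $\psi/\phi$ as in Section \ref{Subsection tilt}.

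Call an object \emph{pure} if it has no non-zero subobject with $\phi=0$. Let $\cA_0$ be the Serre subcategory on which $\phi=\psi=0$.

\begin{lemma}\label{Lem tilting}
Every object of $\cA$ has an HN filtration. Suppose in addition that
\begin{itemize}
\item[$(*)$] every chain $N_0\subseteq N_1\subseteq\cdots$ of pure objects with $N_i/N_0\in\cA_0$ is stationary.
\end{itemize}
Let $\cA^\sharp$ be the tilted heart, whose objects have $\cH^{-1}_\cA$ of slopes $\leq0$ and $\cH^0_\cA$ of slopes $>0$. Then $\cA^\sharp$ is Noetherian.
\end{lemma}

\begin{proof}
Every object has a largest subobject with $\phi=0$, and the quotient is pure. So let $E$ be pure. We claim that the slopes of its subobjects are bounded above. If $E$ is not semistable, it has a subobject $A$ with $0<\phi(A)<\phi(E)$. Enlarging $A$, we may assume that $E/A$ is pure, and the claim follows by induction on $\phi(E)$. By discreteness the largest slope is attained. Take a maximal subobject of that slope. The quotient is pure, and all its subobjects have smaller slope. Induction on $\phi(E)$ now gives the HN filtration.

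Let $B_1\subseteq B_2\subseteq\cdots\subseteq E$ in $\cA^\sharp$. We are free to discard initial terms and to divide everything by one of the $B_i$. Since $\psi$ is non-negative on $\cA^\sharp$ and discrete, we may assume that $\psi(B_i)=0$. Then $\cH^0_\cA(B_i)\in\cA_0$.

The chain $\cH^{-1}_\cA(B_i)\subseteq\cH^{-1}_\cA(E)$ is constant from some index $l$ on. For $i\geq l$, the pure object $\cH^{-1}_\cA(B_i/B_l)$ embeds in $\cH^0_\cA(B_l)$, so it vanishes. We may thus assume that $B_i\in\cA_0$. The maps $B_i\to B_{i+1}$ are then injective in $\cA$, because their kernels are pure.

The images of the $B_i$ in $\cH^0_\cA(E)$ also stabilize, so we may assume that they are zero. We obtain exact sequences
$$0\to\cH^{-1}_\cA(E)\to\cH^{-1}_\cA(E/B_i)\to B_i\to0,$$
whose middle terms form a chain of pure objects. By $(*)$, the $B_i$ stabilize.
\end{proof}

\subsection{Construction of the heart}

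Let $\omega$ be admissible. By Hard Lefschetz, sending a K\"ahler class to its square gives a submersion to the dual of $NS(X)_\RR$. So there are K\"ahler classes arbitrarily close to $\omega$ whose square is rational on $NS(X)$. Rescaling one of them, we obtain $\theta$ such that \eqref{Eq close} holds and $d$ has discrete image. Take $k\geq k_0$ with $k^2V\in\QQ$. Then $f$ also has discrete image.

First apply Lemma \ref{Lem tilting} to $\Coh(X)$, with $(\phi,\psi)=(R,d)$. Condition $(*)$ holds because all the $N_i$ lie in $N_0^{\vee\vee}$. Hence $\Coh^0$ is Noetherian.

Next apply it to $\Coh^0$, with $(\phi,\psi)=(d,f)$. Now $\cA_0$ consists of the sheaves of finite support. To check $(*)$, we use the duality $\DD=R\mathcal{H}om(-,\cO)$. Let $N$ be pure, so that it receives no non-zero map from a sheaf of dimension at most one.

If $\cH^j(\DD N)$ is the top non-zero cohomology sheaf, there is a non-zero map $\DD N\to\cO_x[-j]$ for some point $x$. Its dual is a non-zero map $\cO_x[j-3]\to N$, which forces $j\leq2$.

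The sheaf $\cH^2(\DD N)$ has dimension at most one, since this holds for $\mathcal{E}xt^2(\cH^0(N),\cO)$ and $\mathcal{E}xt^1(\cH^{-1}(N),\cO)$. Suppose it had a non-zero quotient $Q$ of pure dimension one. Dualizing $\DD N\to Q[-2]$ would give a non-zero map $\mathcal{E}xt^2(Q,\cO)\to N$, contrary to purity. So $\cH^2(\DD N)$ has finite length.

For a chain as in $(*)$, the exact sequence
$$\cH^2(\DD N_0)\to\mathcal{E}xt^3(N_i/N_0,\cO)\to\cH^3(\DD N_i)=0$$
now bounds the length of $N_i/N_0$. Thus $(*)$ holds, and $\mathcal B:=(\Coh^0)^\sharp$ is a Noetherian heart.

\subsection{Proof of Theorem \ref{Thm main}}

Fix $a>a_0$ and write $Z=Z_{a,k}$, so that $\operatorname{Im}Z=kf$. Put $\epsilon=(a-a_0)k^2/2$. By Theorem \ref{Thm BMT general},
\begin{equation}\label{Eq real part}
\Real Z(N)\geq\epsilon\,d(N)\qquad\text{if $N$ is $\nu$-semistable and }|\nu(N)|\leq k/4 .
\end{equation}

\smallskip
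\noindent\emph{Positivity and HN filtrations.} We have $f\geq0$ on $\mathcal B$. An object of $\mathcal B$ with $f=0$ is an extension of a sheaf of finite support by $N[1]$, where $N$ is zero or $\nu$-semistable with $\nu(N)=0$. If the object is non-zero, then $\Real Z<0$ on it by \eqref{Eq real part}. So $Z$ is a stability function on $\mathcal B$. A stability function on a Noetherian abelian category whose imaginary part has discrete image has the HN property \cite[Proposition 4.10]{MS}.

\smallskip
\noindent\emph{The support property.} Let $E\in\mathcal B$ be $Z$-semistable. Every subobject $A\subseteq E$ satisfies
\begin{equation}\label{Eq sub}
\Real Z(A)\geq\min\big(0,\Real Z(E)\big).
\end{equation}
If $E$ has phase one, this follows from $\Real Z(E/A)\leq0$. Otherwise it follows because the phase and the imaginary part of $Z(A)$ are at most those of $Z(E)$.

Let $E_j$ be the $\nu$-HN factors of the two cohomology objects of $E$ in $\Coh^0$. Then
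$$\sum|f(E_j)|=f(E)\leq|Z(E)|/k .$$
The factors with $-k/4\leq\nu\leq0$ make up an object $N$ such that $N[1]\subseteq E$ in $\mathcal B$. Those with $0<\nu\leq k/4$ make up a quotient $N'$ of $E$ in $\mathcal B$. Apply \eqref{Eq sub} to $N[1]$ and to the kernel of $E\to N'$. With \eqref{Eq real part}, this gives
$$\epsilon\,d(N)\leq|Z(E)|,\qquad \epsilon\,d(N')\leq|Z(E)| .$$
Each remaining factor has $d(E_j)\leq4|f(E_j)|/k$. So $\sum d(E_j)$ is bounded by a fixed multiple of $|Z(E)|$. By Lemma \ref{Lem tilt support}, so are $|\ch_0(E)|$ and $\|\ch_1(E)\|$. By \eqref{Eq Z}, the same then holds for $|\omega\cdot\ch_2(E)|$ and $|\ch_3(E)|$.

\smallskip
\noindent\emph{Skyscraper sheaves.} We have $\cO_x\in\mathcal B$ and $Z(\cO_x)=-1$. A subobject $A\subseteq\cO_x$ in $\mathcal B$ lies in $\Coh^0$, has positive $\nu$-slopes, and satisfies $f(A)=0$. It is therefore a sheaf of finite support. The kernel of $A\to\cO_x$ in $\Coh^0$ is pure, hence zero. So $A$ is $0$ or $\cO_x$, and $\cO_x$ is stable of phase one. \qed

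\end{document}
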